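# Nearly tight load bounds for job shop scheduling

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L$ be the larger of the maximum machine load and the maximum job length in a job shop, and let $\mu$ be the maximum number of operations in a job. We prove that there is always a preemptive schedule of length $O(3^{\log^*\mu}L)$ and a nonpreemptive schedule of length $O(3^{\log^*\mu}L\log 2\mu)$. Both can be found in randomized polynomial time. The previous general bounds lost roughly a logarithm and a squared logarithm, respectively. The new bounds are optimal up to the factor $3^{\log^*\mu}$, and they extend to flexible job shops. We also obtain a constant-factor approximation for total weighted completion time in preemptive job shops.

## 1. Background and results

A job shop has $m$ machines and $n$ jobs. A job is a sequence of operations that must be processed in order. Each operation has a prescribed machine and a positive processing time. A machine processes one operation at a time, and a job may visit a machine many times. In a *preemptive* schedule, operations may be interrupted and resumed.

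Let $p_{jM}$ be the total time that job $j$ needs on machine $M$, and put
$$C=\max_M\sum_j p_{jM},\qquad D=\max_j\sum_M p_{jM},\qquad L=\max(C,D).$$
Every schedule has length at least $L$. Let $\mu$ be the maximum number of operations in a job, and let $\kappa\le\min(m,\mu)$ be the maximum number of distinct machines visited by a job. As usual, $\log^*x$ is the number of applications of $\log_2$ needed to bring $x$ to at most $1$.

Zheng, Qu, Cai and Mao [1] show that the fluid workload bound of a flexible job shop is attained up to an additive constant when the shop and the job mix are fixed and the number of copies grows. Their constant depends on the shop and the mix. We study the underlying uniform question: over all shops, how far can the optimum be from the load bound?

### Previous results

A shop is *acyclic* if no job visits a machine twice. Bounds involving $\log L$ or the largest processing time $p_{\max}$ assume integer times.

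- **General shops without preemption.** Shmoys, Stein and Wein [2] obtained length $O(L\log^2(m\mu)/\log\log(m\mu))$. Goldberg, Paterson, Srinivasan and Sweedyk [3] improved this to $O(L\log^2(m\mu)/(\log\log(m\mu))^2)$.
- **General shops with preemption or unit times.** The best approximation ratio was $O(\log m/\log\log m)$, due to Bansal, Kimbrel and Sviridenko [4].
- **Acyclic shops.** Leighton, Maggs and Rao [5] obtained $O(L)$ for unit times. For arbitrary times, Feige and Scheideler [6] obtained $O(L\log L\log\log L)$ without preemption and $O(C+D\log\log p_{\max})$ with preemption. They also gave nonpreemptive instances requiring $\Omega(L\log L/\log\log L)$.
- **Hardness.** Mastrolilli and Svensson [7] showed that the nonpreemptive problem has no $O(\log^{1-\varepsilon}L)$-approximation unless NP has quasi-polynomial Las Vegas algorithms.

### New results

All algorithms below are randomized, always output a feasible schedule, and run in expected time polynomial in the explicit list of operations.

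**Theorem 1.** Every job shop has a preemptive schedule of length $O(3^{\log^*\kappa}L)$. If all operations have unit length, the same bound holds without preemption. The schedules can be found in polynomial time.

**Theorem 2.** Every job shop has a nonpreemptive schedule of length $O(3^{\log^*\kappa}L\log 2\mu)$, and one can be found in polynomial time. There are instances with arbitrarily large $\mu$ that require length $\Omega(L\log\mu)$.

The factor $3^{\log^*\kappa}$ grows more slowly than every fixed iterate of the logarithm. For integer times we have $\mu\le L$, so Theorem 2 gives a $(\log L)^{1+o(1)}$-approximation. This matches the exponent in the hardness result of [7], and it improves the bound $O(L\log L\log\log L)$ even for acyclic shops.

In a *flexible* job shop, operation $o$ may be assigned to any eligible machine $M$, where it takes time $t_{oM}$. Let $L_F$ be the least number for which there are $x_{oM}\ge0$, supported on eligible pairs, with
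$$\sum_Mx_{oM}=1,\qquad \sum_ot_{oM}x_{oM}\le L_F,\qquad \sum_{o\in j}\sum_Mt_{oM}x_{oM}\le L_F$$
for all $o$, $M$ and $j$, respectively. This is the fluid relaxation of [1] with job-length constraints added, and it is a lower bound on the makespan.

**Corollary 3.** For every flexible job shop one can find in polynomial time a preemptive schedule of length $O(3^{\log^*\mu}L_F)$ and a nonpreemptive schedule of length $O(3^{\log^*\mu}L_F\log2\mu)$.

**Theorem 4.** Minimizing total weighted completion time in a preemptive job shop has a polynomial-time algorithm whose expected cost is within an absolute constant factor of the optimum.

I do not prove that the factor $3^{\log^*\kappa}$ can be removed. The hidden constants are very large, and I have not optimized them.

### Outline

Section 2 runs a closed queueing network in equilibrium. In time $O(L)$ it completes all jobs except a sparse random set. Section 3 makes that set exponentially sparser at the cost of a factor $3$ in time. Section 4 eliminates it once it is sparse enough. Section 5 deduces the theorems.

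## 2. Completing most jobs in linear time

In Sections 2–4 all operations have unit length, and schedules assign operations to integer slots. For a positive integer $T$, an instance is *$T$-bounded* if $C,D\le T$. A *partial schedule with leftover $F$* is a feasible schedule of all jobs outside $F$.

**Lemma 5.** Let $0<\varepsilon<1$ and $Z=\lceil40T/\varepsilon^2\rceil$. Every $T$-bounded instance has a random partial schedule of length at most $Z$ whose leftover satisfies
$$\Pr[A\subseteq F]\le\varepsilon^{|A|}\quad\text{for every set $A$ of jobs.}$$

The construction is a finite, bijective version of the product-form networks with preemptive last-come-first-served queues [8, 9].

*Proof.* **The network.** Give each job its own directed cycle of *positions*. The cycle has $Z$ *outside* positions, followed by two *inside* positions $o^-,o^+$ for each operation $o$ of the job, in order. Both $o^-$ and $o^+$ belong to the machine of $o$. Each job and each machine has at most $2T$ inside positions.

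A *state* specifies a position for every job and, for every machine, a linear order (a *stack*) on the jobs whose positions belong to that machine. A job is *free* if it is outside or on top of its stack.

The move $\tau_j$ does nothing if $j$ is not free. Otherwise it removes $j$ from its stack, if any, and advances $j$ by one position. If the new position is inside, it puts $j$ on top of the corresponding stack.

This move leaves $j$ free and does not change the positions or relative order of the other jobs. Moving $j$ backward undoes it. Hence $\tau_j$ is a permutation of the finite set of states.

A *sweep* applies $\tau_1,\dots,\tau_n$ in order. Start from a uniformly random state and perform $Z$ sweeps. The final state is also uniform. Let $F_0$ and $F_1$ be the sets of jobs that are inside at the start and at the end, and let $F=F_0\cup F_1$.

**The schedule.** A job $j\notin F$ starts outside and advances in every sweep while outside. It therefore reaches its first inside position within $Z$ sweeps. Since it ends outside, it passes through all its inside positions. Put its operation $o$ in slot $t$ if the first move $o^-\to o^+$ occurs in sweep $t$. The operations of $j$ receive strictly increasing slots.

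Suppose $j$ makes a move $o^-\to o^+$ on machine $M$. Then $j$ stays in the stack of $M$ for the rest of that sweep, and any job placed above it has already used its turn. So no later job in that sweep makes such a move on $M$. The schedule is therefore feasible, whatever the initial state.

**The leftover.** Fix a set $A$ of $a\ge1$ jobs. Consider a state in which all of $A$ is inside. Its *cap* records, for each stack meeting $A$, the segment from the lowest member of $A$ to the top, including the positions and order of its jobs.

Fix a cap containing $k$ jobs. Given a state with this cap, we can move these jobs to outside positions in $Z^k$ ways. The resulting state determines both the original state and the choice made. Thus the probability of this cap is at most $Z^{-k}$.

To count caps, order the segments by the indices of their bottom jobs and read each from bottom to top. A cap is determined by:

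- the set of bottom jobs, in at most $2^a$ ways;
- the numbers of members of $A$ in the segments, in at most $2^a$ ways;
- the lengths $i_1,\dots,i_a\ge0$ of the runs of nonmembers following the successive members of $A$;
- the position of each of its $k=a+i_1+\dots+i_a$ entries.

Each position has at most $2T$ choices, because for a bottom entry the job is known and for any other entry the machine is known. A position identifies its job. With $x=2T/Z\le\varepsilon^2/20$, we obtain
$$\Pr[\text{all of $A$ is inside}]\le4^a\sum_{i_1,\dots,i_a\ge0}x^{a+i_1+\dots+i_a}=\Big(\frac{4x}{1-x}\Big)^a\le(\varepsilon/2)^{2a}.$$

If $A\subseteq F$, then $A$ splits into a subset of $F_0$ and a subset of $F_1$. There are $2^a$ splits, and in each one some part has size at least $a/2$. Hence $\Pr[A\subseteq F]\le2^a(\varepsilon/2)^a=\varepsilon^a$. ∎

**Sampling the initial state.** Let $f(j)$ be the machine containing $j$, or $*$ if $j$ is outside. In a uniform state, the probability of $f$ is proportional to
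$$Z^{|f^{-1}(*)|}\prod_{j:f(j)\ne*}2p_{j,f(j)}\prod_M|f^{-1}(M)|!\,.$$
Given $f$, the positions and stack orders are independent and uniform.

Consider the Markov chain that picks a uniform job $j$ and resamples $f(j)$ given the other values. The weight of $*$ is $Z$. The weight of $M$ is $2p_{jM}(1+n_M)$, where $n_M$ counts the other jobs at $M$.

Suppose two maps differ at just one job, with values $M$ and $M'$, and put $p_{j*}=0$. For any other job $j$, the two resampling laws have total variation distance at most $2(p_{jM}+p_{jM'})/Z$. These distances sum to at most $4T/Z\le1/10$. One coupled step thus leaves expected Hamming distance at most $1-0.9/n$. By path coupling [10], $O(n\log(n/\eta))$ steps give a sample within total variation distance $\eta$.

## 3. Making the leftover exponentially sparser

The next step can leave groups of jobs unfinished together, so we need a notion of sparseness that allows this.

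A *family* is a collection of pairwise disjoint nonempty sets of jobs. For a family $\mathcal A$, write $\|\mathcal A\|=\sum_{X\in\mathcal A}|X|$. For a function $\pi$ on sets, write $\pi(\mathcal A)=\prod_{X\in\mathcal A}\pi(X)$. A family *covers* $j$ if one of its members contains $j$.

**Definition.** Let $R\ge64$ be a power of two and let $\delta=R^{-20}$. Let $F$ be a random set of jobs, given with a partition $\mathcal X$ into *clumps*. We call $F$ *$R$-thin* if there is a deterministic function $\pi\ge0$ such that

- **(T1)** $\Pr[\mathcal A\subseteq\mathcal X]\le\pi(\mathcal A)$ for every family $\mathcal A$;
- **(T2)** $\sum_{X\ni j}\pi(X)e^{|X|/R}\le\delta$ for every job $j$.

For any fixed set $W$ of jobs, (T2) gives
$$\sum_{\substack{\mathcal A:\text{ every member}\\\text{meets }W}}\pi(\mathcal A)e^{\|\mathcal A\|/R}\le\prod_{X\cap W\ne\emptyset}\big(1+\pi(X)e^{|X|/R}\big)\le e^{\delta|W|}.\tag{1}$$
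The clumps that meet $W$ form one such family, and its total size is at least $|F\cap W|$. So (T1) and (1) imply
$$\mathbb E\,e^{|F\cap W|/R}\le e^{\delta|W|}.\tag{2}$$

Let $P(R,g)$ be the following statement: *for every $T$, every $T$-bounded instance has a random partial schedule of length at most $gT$ with $R$-thin leftover.*

Lemma 5 with $\varepsilon=64^{-20}/2$ proves $P(64,g_0)$ for the absolute constant $g_0=40/\varepsilon^2$. Use singleton clumps, and let $\pi$ equal $\varepsilon$ on singletons and $0$ elsewhere.

**Lemma 6.** $P(R,g)$ implies $P(2^R,3g)$.

*Proof.* Fix a $T$-bounded instance and put
$$r=R^3,\qquad q=e^{-R^2/4}.$$
We apply $P(R,g)$ once to the instance and once to $r$ copies of most of the leftover.

**Heavy and light pairs.** A pair $(j,M)$ with $p_{jM}>0$ has *level* $l\ge0$ if $2^{-l-1}T<p_{jM}\le2^{-l}T$. The pair and its level are *light* if $2^l\ge R^8$, and *heavy* otherwise.

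Let $G$ be the graph joining two jobs if they are heavy on a common machine. A heavy pair has $p_{jM}>T/R^8$, so $G$ has maximum degree at most $R^{16}$. Two disjoint sets of jobs are *adjacent* if an edge of $G$ runs between them. A nonempty family is *connected* if it is connected under this adjacency.

For a light level $l$, the *class* $Q=Q(M,l)$ consists of the jobs having level $l$ on $M$. A job lies in fewer than $2^{l+1}$ classes of level $l$. Define the threshold
$$b(Q)=4R\delta|Q|+2^{l/2}.$$
A family $\mathcal B$ is *crowded* if, for some class $Q$, every member of $\mathcal B$ meets $Q$ and $\|\mathcal B\|\ge b(Q)$. All these notions depend only on the instance.

**Construction.** Apply $P(R,g)$, obtaining a partial schedule with clumps $\mathcal X$ and weights $\pi$. To *discard* a family of clumps means to remove them from further consideration and make their union one clump of the new leftover.

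1. While some class $Q$ contains at least $b(Q)$ jobs of the remaining clumps, discard the family of all remaining clumps meeting $Q$. This family is crowded.
2. Split the remaining clumps into connected components. Discard each component having more than $r$ jobs. Call the others *small*.
3. Form an instance $I'$ with copies $(j,1),\dots,(j,r)$ of every job $j$ in a small component. In copy $(j,i)$, replace machine $M$ by $(M,i)$ if $(j,M)$ is heavy, and by $(M,0)$ if it is light.

The instance $I'$ is $T$-bounded. This is clear for the job lengths and for the machines $(M,i)$ with $i\ge1$. After step 1, the remaining light load on $M$ is at most
$$\sum_{l\text{ light}}2^{-l}T\,b(Q(M,l))\le8R\delta T+4R^{-4}T\le T/r,$$
where we used $\sum_l2^{-l}|Q(M,l)|\le2$. So $(M,0)$ has load at most $T$.

4. Apply $P(R,g)$ to $I'$ with fresh randomness, obtaining a leftover $F'$. A small component with job set $K$ is *rescued* if $K\times\{i\}$ is disjoint from $F'$ for some $i$. For each rescued component, choose one such $i$ and keep those copies. Delete all other copies, and discard each component that is not rescued.

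The jobs of small components that are heavy on a given machine $M$ are pairwise adjacent in $G$, so they lie in one component. The kept copies therefore use at most two versions of $M$, namely $(M,0)$ and one $(M,i)$. Doubling every slot gives a feasible schedule of the rescued jobs on the real machines, of length at most $2gT$. Append it to the first schedule. The total length is at most $3gT$.

**Verification of (T1).** Condition on the first application, and fix $t$ small components. Let $W$ be the set of all copies of their jobs, so $|W|\le tr^2$. If none of them is rescued, then $|F'\cap W|\ge tr$. By (2) and Markov's inequality, this has probability at most
$$e^{\delta tr^2-tr/R}=e^{t(R^{-14}-R^2)}\le q^t.\tag{3}$$

Define
$$\theta(\mathcal B)=\mathbf 1[\mathcal B\text{ crowded}]+\mathbf 1[\mathcal B\text{ connected},\ \|\mathcal B\|>r]+q\,\mathbf 1[\mathcal B\text{ connected}],$$
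$$\pi'(Y)=\sum_{\mathcal B:\ \bigcup\mathcal B=Y}\theta(\mathcal B)\,\pi(\mathcal B).$$

Suppose the disjoint sets $Y_1,\dots,Y_s$ are all new clumps. Each $Y_a$ is the union of a family $\mathcal B_a\subseteq\mathcal X$ discarded in step 1, 2 or 4. Fix these families and steps, and let $t$ be the number assigned to step 4. By (T1) for $\mathcal X$ and by (3), this outcome has probability at most $q^t\prod_a\pi(\mathcal B_a)$. Summing over the choices gives at most $\prod_a\pi'(Y_a)$.

**Connected families.** Put $\omega(X)=\pi(X)e^{|X|/(2R)}$. We claim that for every $j$,
$$\sum_{\mathcal B\text{ connected, covering }j}\omega(\mathcal B)\le\delta.\tag{4}$$
This is a cluster estimate in the style of Kotecký and Preiss [11]. We prove it for families with at most $s$ members, by induction on $s$. The case $s=0$ is empty.

Remove from $\mathcal B$ the member $X$ containing $j$. The rest splits into connected families with fewer than $s$ members. Each covers a $G$-neighbor of $X$, and different families cover different jobs. Since $X$ has at most $R^{16}|X|$ neighbors, the sum is at most
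$$\sum_{X\ni j}\omega(X)(1+\delta)^{R^{16}|X|}\le\sum_{X\ni j}\pi(X)e^{|X|/R}\le\delta.$$
Here we used $R^{16}\delta\le1/(2R)$. This proves (4).

**Crowded families.** Suppose $\mathcal B$ is crowded because of the class $Q$. Then $\pi(\mathcal B)e^{\|\mathcal B\|/(4R)}\le\omega(\mathcal B)e^{-b(Q)/(4R)}$. To sum over such families covering $j$, first choose the member $X\ni j$, then a class $Q$ meeting $X$, and then use (1) for the other members. This gives
$$\begin{aligned}\sum_{\mathcal B\text{ crowded, covering }j}\pi(\mathcal B)e^{\|\mathcal B\|/(4R)}&\le\sum_{X\ni j}\omega(X)\sum_{Q\text{ meeting }X}e^{\delta|Q|-b(Q)/(4R)}\\&\le\sum_{X\ni j}\omega(X)\,|X|\sum_{l\text{ light}}2^{l+1}e^{-2^{l/2}/(4R)}\\&\le2R\delta q.\end{aligned}\tag{5}$$
The last line uses $|X|\le2Re^{|X|/(2R)}$ and (T2). It also uses that consecutive terms of the sum over $l$ have ratio at most $1/2$, so that this sum is at most $4R^8e^{-R^3/4}\le q$.

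**Verification of (T2).** By (4) and (5),
$$\sum_{Y\ni j}\pi'(Y)e^{|Y|/(4R)}\le2R\delta q+\delta e^{-r/(4R)}+q\delta=(2R+2)\delta q\le q.$$
Since $R\ge64$, we have $q\le e^{-16R}\le(2^R)^{-20}$ and $4R\le2^R$. The new leftover is therefore $2^R$-thin. ∎

## 4. Completing every job

Call two jobs *neighbors* if they visit a common machine.

**Lemma 7.** If every job of a $T$-bounded instance has at most $\Delta$ neighbors, where $\Delta\ge1$, then the instance has a schedule of length $O(3^{\log^*\Delta}T)$. It can be found in expected time polynomial in $n$, $T$ and $\Delta$.

The proof adapts the Lipschitz percolation argument of Dirr, Dondl, Grimmett, Holroyd and Scheutzow [12].

*Proof.* Let $R_0=64$ and $R_{i+1}=2^{R_i}$. Let $k$ be least with $R_k\ge\Delta$, so $k\le\log^*\Delta$. Put $R=R_k$ and $g=3^kg_0$. By Lemma 6, $P(R,g)$ holds. Take independent samples $S_1,S_2,\dots$ of the resulting partial schedule, with leftovers $F_h$, clumps $\mathcal X_h$ and common weights $\pi$.

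**Heights.** Give each job the height $h_j=1$. Repeatedly increase some $h_j$ by one if either

- $j\in F_{h_j}$, or
- some neighbor $j'$ has $h_{j'}\ge h_j+2$.

Suppose this process stops. Then every job $j$ is completed by $S_{h_j}$, and the heights of neighbors differ by at most one. In particular, neighbors whose heights have the same parity have equal heights.

Run all jobs of odd height together, each at the times given by its own sample. Then do the same for even heights. In each half, every machine follows a single sample, so the schedule is feasible. Its length is at most $2gT$.

**Termination.** Consider walks on pairs $(j,h)$, $h\ge1$, with two kinds of steps:

- an *up step* from $(j,h)$ to $(j',h+1)$, where $j'$ is a neighbor of $j$;
- a *down step* from $(j,h)$ to $(j',h-1)$, labelled by a set $X$ containing $j$ and $j'$, where $j'=j$ is allowed.

A walk is *valid* if every down step from a height $h$ has its label in $\mathcal X_{h-1}$.

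Say that $(j,h)$ is *reached* if $h_j$ ever equals $h$. When a pair $(j,h)$ with $h\ge2$ is reached, the rule applied gives a valid step from it to a pair reached earlier. So every reached pair has a valid walk to height $1$.

In a shortest such walk, no two down steps from the same height have the same label. Otherwise one down step would lead from the start of the first to the end of the second. A fixed walk with this property is valid with probability at most the product of $\pi(X)$ over its labels, by (T1) and independence of the samples.

An up step has at most $\Delta\le R$ choices. The choices for a down step from $j$ have total weight
$$\sum_{X\ni j}|X|\,\pi(X)\le R\cdot R^{-20}=R^{-19}.$$
A walk from height $h$ to height $1$ with $u$ up steps has $u+h-1$ down steps. Hence, for $h\ge2$,
$$\Pr[(j,h)\text{ is reached}]\le\sum_{u\ge0}2^{2u+h-1}R^uR^{-19(u+h-1)}\le2(2R^{-19})^{h-1}\le2^{-h}.$$
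With probability at least $3/4$, no job reaches height $h^*=\lceil\log_2n\rceil+2$. The process then stops within $nh^*$ steps.

**Running time.** The constructions use the clumps but never the weights $\pi$. One sample makes $2^k$ calls to Lemma 5. Since $R_i<\Delta$ for $i<k$, every instance in the recursion has at most $n\prod_{i<k}R_i^3\le n\Delta^6$ jobs.

Draw each initial state within total variation distance $1/(4h^*2^k)$, as in Section 2. An attempt using $h^*$ samples then takes polynomial time and succeeds with probability at least $1/2$. Restart if some job reaches height $h^*$. ∎

## 5. Proofs of the main results

### Proof of Theorem 1

We first reduce the number of neighbors by splitting each machine into slower virtual machines. The grouping is like that of Shmoys and Tardos [13].

For a machine $M$, sort the jobs visiting it by nonincreasing $p_{jM}$. Cut the list into groups $J_1,J_2,\dots$ of $\kappa$ jobs each, the last possibly smaller. Let $\lambda_i=\sum_{j\in J_i}p_{jM}$. Give group $J_i$ its own virtual machine with speed $\sigma_i$, where
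$$\sigma_1=1,\qquad\sigma_i=\lambda_{i-1}/L\quad(i\ge2).$$
An operation of length $p$ takes time $p/\sigma_i$ there. Note that $\sum_i\sigma_i\le2$.

Every virtual machine has load at most $L$, because $\lambda_1\le L$ and $\lambda_i\le\lambda_{i-1}$. If $j\in J_i$ with $i\ge2$, then $p_{jM}\le\lambda_{i-1}/\kappa$, so $p_{jM}/\sigma_i\le L/\kappa$. Thus every job has virtual length at most $2L$. It also has at most $\kappa^2$ neighbors.

Let $N$ be the total number of operations. Round each virtual processing time up to a multiple of $L/N$, and split it into unit operations of duration $L/N$. The result is a $3N$-bounded instance. Since $\log^*(\kappa^2)\le\log^*\kappa+O(1)$, Lemma 7 gives a preemptive schedule of the virtual shop of length $O(3^{\log^*\kappa}L)$.

Now stretch each slot to duration $2L/N$. Within it, the real machine $M$ runs the current operation of its $i$th virtual machine for time $\sigma_iL/N$, for $i=1,2,\dots$ in turn. It idles in place of any work added by rounding. This fits because $\sum_i\sigma_i\le2$. Each job uses at most one virtual machine per slot, so we obtain a feasible preemptive schedule of the required length.

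Finally, suppose all original operations have unit length. Let $[a_o,b_o]$ run from the start to the completion of $o$ in the preemptive schedule. Allow $o$ to use any integer slot inside $[2a_o,2b_o]$. These slots form a nonempty interval.

If they all lie in an integer interval $[u,v]$, then $[2a_o,2b_o]\subset(u-1,v+1)$. So one machine has fewer than $(v-u+2)/2$ such operations, and hence at most $v-u$. By Hall's theorem, the operations of each machine can be matched to distinct allowed slots. This preserves the order within jobs and at most doubles the length. ∎

### Proof of Theorem 2

**Upper bound.** We use a variant of the dyadic flattening in [2]. After every operation, insert a dummy operation of length $L/\mu$ on a machine private to its job. This at most doubles $L$ and increases $\kappa$ by at most one. Theorem 1 gives a preemptive schedule inside $[0,H]$, where $H=O(3^{\log^*\kappa}L)$.

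The *window* of an original operation $o$ runs from its start to the completion of its dummy. Every window has length at least $L/\mu$. The windows of one job occur in order and have disjoint interiors.

Let $I_o$ be a longest dyadic subinterval of $[0,H]$ contained in the window of $o$. The window has length less than $4|I_o|$. It therefore lies in the interval of length $7|I_o|$ concentric with $I_o$. Consequently, for each dyadic interval $I$ and each machine, the operations on that machine with $I_o=I$ have total length at most $7|I|$. Each job has at most one operation with $I_o=I$.

For each $I$ that occurs, create a block of length $7|I|$ in which every machine runs these operations consecutively, without preemption. Concatenate the blocks in order of the left endpoints of their intervals, breaking ties arbitrarily. This respects the order within each job.

Since $|I_o|>L/(4\mu)$, only $O(\log(4\mu H/L))=O(\log2\mu)$ dyadic levels occur. Each level contributes at most $7H$, which proves the bound.

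**Lower bound.** This is a simple form of the frequency constructions in [6, 7]. Take $d$ machines and $d$ jobs, and put $U=d\,3^d$. Job $f$ consists of $3^f$ rounds. Each round is a *long* operation of length $U/3^f$ on machine $f$, followed by unit operations on machines $1,\dots,f-1$. Then $\mu=U$ and $L\le2U$.

In a nonpreemptive schedule, let $B_f$ be the set of times at which job $f$ runs long operations, so $|B_f|=U$. For $e<f$, a long operation of job $e$ overlaps at most one long operation of job $f$, because job $f$ needs machine $e$ between any two of them. Hence $|B_e\cap B_f|\le3^{e-f}U$. The makespan is at least
$$\Big|\bigcup_fB_f\Big|\ge\sum_f\Big(U-\sum_{e<f}3^{e-f}U\Big)\ge\frac{dU}2=\Omega(L\log\mu).\qquad∎$$

### Proof of Corollary 3

Solve the linear program and put $\bar t_o=\sum_Mt_{oM}x_{oM}\le L_F$. Delete all pairs with $t_{oM}>2\bar t_o$ and renormalize. By Markov's inequality, each variable at most doubles.

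The rounding theorem of Lenstra, Shmoys and Tardos [14] turns a fractional assignment with loads at most $\Lambda$, using only times at most $t$, into an integral assignment within its support with loads at most $\Lambda+t$. It runs in polynomial time. Here $\Lambda=t=2L_F$, so we obtain a job shop with $C\le4L_F$. Every operation has length at most $2\bar t_o$, so $D\le2L_F$. Apply Theorems 1 and 2. ∎

### Proof of Theorem 4

We combine Lemma 5 with the standard doubling method [15]. Given weights $w_j\ge0$, minimize $\sum_jw_jy_j$ subject to $y_j\ge\sum_Mp_{jM}$ and
$$\sum_{j\in S}p_{jM}\,y_j\ge\frac12\Big(\sum_{j\in S}p_{jM}\Big)^2+\frac12\sum_{j\in S}p_{jM}^2$$
for all machines $M$ and job sets $S$. These inequalities hold for the completion times of every preemptive schedule and can be separated in polynomial time [16]. They imply that the jobs with $y_j\le t$ have lengths at most $t$ and machine loads at most $2t$.

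Scale time so that $\min_jy_j=1$. In phase $i=0,1,2,\dots$, take the unfinished jobs with $y_j\le2^i$. Round and split their operations into units of duration $2^i/N$, where $N$ is again the total number of operations. This gives a $3N$-bounded instance. Apply Lemma 5 with $\varepsilon=1/8$ and sampling error at most $1/8$.

The phase lasts $O(2^i)$. Conditional on the past, each participating job remains unfinished with probability at most $1/4$. If job $j$ first participates in phase $i_0$, then $2^{i_0}<2y_j$, and its expected completion time is
$$O\Big(\sum_{s\ge0}2^{i_0+s}4^{-s}\Big)=O(y_j).$$
Multiplying by $w_j$ and summing proves the theorem. ∎
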